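\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\newenvironment{subproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\title{Clique minors in large $(t+1)$-connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $t$, every sufficiently large $(t+1)$-connected graph contains $K_t$ as a minor.
The bound on the connectivity is the best possible. Rooted minors behave differently: to force $K_t$
at $t$ prescribed vertices of a large graph, connectivity $2t+1$ suffices and $(4/3-o(1))t$ is needed.
\end{abstract}

\section{Introduction}

Much of what is known about graphs without $K_t$ minors was discovered in attempts to prove Hadwiger's conjecture~\cite{hadwiger} that they are $(t-1)$-colorable.
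The conjecture was recently disproved for large $t$~\cite{openai}, its linear relaxation was proved~\cite{ns}, and the case $t=7$ remains open.
Work on small cases relies on exact density bounds, starting with those of Mader~\cite{mader}.
In this direction, Dvořák~\cite{dvorak} proved that a $5$-connected $n$-vertex graph with at least $4n-10$ edges has a $K_5$ minor \emph{rooted} at any five vertices, that is, with one of these vertices in each branch set. This led to progress on the case $t=7$~\cite{dnr}.

Such formulas do not extend to all $t$. Kostochka~\cite{kostochka} and Thomason~\cite{thomason} showed that the average degree needed to force $K_t$ is of order $t\sqrt{\log t}$, and Wollan~\cite{wollan} proved that the same order suffices for rooted minors in $t$-connected graphs.
However, the extremal graphs are assembled from random graphs of bounded size, and one expects large highly connected graphs to need no assumption on density at all.
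Indeed, Böhme, Kawarabayashi, Maharry, and Mohar~\cite{bkmm} proved that every sufficiently large $\frac{31}{2}(t+1)$-connected graph has a $K_t$ minor.

Connectivity $t$ is not enough for $t\ge5$: add $t-5$ universal vertices to a $5$-connected planar graph.
Around 2010, Norin and Thomas announced that every large $t$-connected graph without a $K_t$ minor is a subgraph of such an example (see~\cite{thomas,fkmpw}).
This would imply that connectivity $t+1$ suffices, a consequence which has already been used, for instance by Wood~\cite{wood}.
No proof of either statement has appeared for general $t$.
The case $t=5$ is Wagner's theorem, the case $t=6$ was proved by Kawarabayashi, Norin, Thomas, and Wollan~\cite{kntw1,kntw2}, and the case $t=7$ was proved very recently by Erginsoy~\cite{erginsoy}.
As our main result, we determine the connectivity threshold for all $t$.

\begin{theorem}\label{thm-main}
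For every $t$ there exists $n_t$ such that every $(t+1)$-connected graph with at least $n_t$ vertices contains $K_t$ as a minor.
\end{theorem}

We do not prove the full structural statement about $t$-connected graphs; the additional unit of connectivity is used in several places.

In Dvořák's theorem, prescribing the roots costs about as much as adding one vertex to the clique.
We show that for connectivity thresholds in large graphs, the cost is a constant factor.

\begin{theorem}\label{thm-rooted}
Every sufficiently large $(2t+1)$-connected graph has a $K_t$ minor rooted at any $t$ vertices.
For every $\varepsilon>0$ and all sufficiently large $t$, there are arbitrarily large graphs of connectivity at least $(4/3-\varepsilon)t$ for which this conclusion fails.
\end{theorem}

\subsection{AI usage declaration}

The arguments and the text of this paper were produced by an AI system. They have not been formally verified.

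\section{Proof ideas}

Suppose first that the graph has a long sequence of nested separations of bounded order.
By Ramsey's theorem, we can assume that all parts of the sequence look alike.
They are crossed by a fixed number of paths, called lanes, and we build minors by sliding tokens between the lanes.
This setting comes from~\cite{bmm,kntw1}.
The token game and the use of the blocks of the graph of lanes come from the work of Fröhlich, Kawarabayashi, Müller, Pott, and Wollan~\cite{fkmpw} on linkages.

Two further steps give the exact bound.
First, we close some of the lanes into a ring, which lets every token live twice.
As a result, a lane with $d$ neighboring lanes and $z$ attached apex vertices yields $K_{2d+z}$.
Second, we show that on average the vertices near such a lane have degree at most $2d+z+2$.
To do so, we push everything we can out of each block of lanes, and observe that what accumulates between the blocks is planar.
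The two bounds differ by two, and so connectivity $t+1$ leaves only one borderline case. It is a flat cylinder, which we handle directly.

If there is no such sequence of separations, then we use the structure theorem as in~\cite{bkmm,fm}.
Euler's formula gives either a large piece of the triangular lattice or a long vortex. Along a long vortex, we repeat the previous argument with the surface acting as one more lane.

\section{Preliminaries}

Graphs are finite and simple. For a set $Y$ of vertices, $N(Y)$ is the set of its neighbors outside $Y$, and $N[Y]=Y\cup N(Y)$.
A set of vertices is \emph{connected} if it induces a connected subgraph.
A \emph{$k$-chain} is a sequence of separations $(A_0,B_0),\ldots,(A_n,B_n)$ of order at most $k$ with $A_i\subseteq A_{i+1}$ and $B_i\supseteq B_{i+1}$.
It is \emph{strict} if the sets $A_i$ are distinct.

We use two forms of the two paths theorem.
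A \emph{cross} on a cyclically ordered set $\Omega$ is a pair of disjoint paths whose four ends alternate in $\Omega$ and which are otherwise disjoint from $\Omega$.

\begin{theorem}[\cite{seymour,thomassen,rs9}]\label{thm-two}
Let $\Omega$ be a cyclically ordered set of vertices of a graph $F$ with no cross on $\Omega$.
\begin{itemize}
\item[(a)] If $|\Omega|=4$, then there are disjoint, pairwise non-adjacent connected sets $Y_1,\ldots,Y_r\subseteq V(F)\setminus\Omega$, each with at most three neighbors,
such that $F-\bigcup Y_i$ can be drawn in a disc with $\Omega$ on the boundary in order.
\item[(b)] If every non-empty subset of $V(F)\setminus\Omega$ has at least four neighbors, then $F$ itself has such a drawing.
\end{itemize}
\end{theorem}

\begin{theorem}[Fabila-Monroy and Wood~\cite{fw}]\label{thm-k4}
A $4$-connected graph has a $K_4$ minor rooted at four given vertices, unless it is planar and these vertices lie on a common face.
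\end{theorem}

The following is a special case of Wilson's theorem on sliding puzzles.

\begin{theorem}[Wilson~\cite{wilson}]\label{thm-wilson}
Let $D$ be a $2$-connected graph containing a triangle. Any placement of fewer than $|V(D)|$ labelled tokens on distinct vertices of $D$
can be turned into any other by sliding tokens along edges to empty vertices.
\end{theorem}

Theorem~\ref{thm-main} is known for $t\le 5$. Until the end of Section~\ref{sec-large}, we fix $t\ge 6$, and $G$ is a $(t+1)$-connected graph without a $K_t$ minor.

\begin{observation}\label{obs-comp}
If $|Z|=t-2$, then $G-Z$ does not contain $t$ disjoint connected sets, each adjacent to all vertices of $Z$.
In particular, for every set $S$, the graph $G-S$ has at most $t2^{|S|}$ components.
\end{observation}
\begin{proof}
The graph $G-Z$ is connected. A shortest path between two of the sets extends these two to adjacent sets and avoids the others.
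Contracting the others into distinct vertices of $Z$ gives $K_t$.
\end{proof}

Finally, we need to find well-linked separations while keeping a numerical weight under control.

\begin{observation}\label{obs-seq}
Let $\gamma_0,\ldots,\gamma_n$ be integers with $|\gamma_i-\gamma_{i-1}|\le W$ and $\gamma_n\le\gamma_0+K$.
If $n$ is large compared with $W$, $K$, and $N$, then there are indices $i_1<\dots<i_N$ such that $\gamma_{i_a}\le\gamma_{i_a-1}$ for all $a$ and $\gamma_{i_1}\ge\dots\ge\gamma_{i_N}$.
\end{observation}
\begin{proof}
If $\gamma_j<\gamma_i-NW$ for some $i<j$, take the indices after $i$ at which the sequence $\gamma_i,\gamma_{i+1},\ldots$ reaches a new minimum.
Otherwise all terms lie in an interval of length $K+2NW$. Hence a fixed proportion of the steps do not increase the value, and $N$ of them end at the same value.
\end{proof}

\begin{lemma}\label{lemma-windows}
For all $k$ and $W$ and every function $h$, there exists $n$ with the following property.
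Let $(A_i,B_i)_{i=0}^n$ be a $k$-chain in a graph, and let $g_0,\ldots,g_n$ be integers with $|g_i-g_{i-1}|\le W$ and $g_n\le g_0$.
Then for some $\ell$, there are $h(\ell)$ intervals of indices of length $\ell$, called \emph{windows}, such that:
\begin{itemize}
\item distinct windows are at distance more than $k+2$;
\item the values of $g$ at the last indices of the windows are non-increasing; and
\item for each window we can choose a separation lying between those indexed by its ends, so that the chosen separations have the same order $p$ and there are $p$ disjoint paths, each meeting all their separators.
\end{itemize}
\end{lemma}
\begin{proof}
For an interval $I=[i,j]$, let $\mu(I)\le k$ be the minimum order of a separation between $(A_i,B_i)$ and $(A_j,B_j)$.
By Menger's theorem, there are $\mu(I)$ disjoint paths from $A_i\cap B_i$ to $A_j\cap B_j$.
Choose $n=\ell_0\gg\ell_1\gg\dots\gg\ell_{k+1}$, each dividing the previous one.
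Suppose that $I$ has length $\ell_a$, that $\mu(I)\ge a$, and that $g$ is no larger at the end of $I$ than at its start; this holds for $I=[0,n]$ and $a=0$.
Cut $I$ into pieces of length $\ell_{a+1}$.
Observation~\ref{obs-seq} gives $h(\ell_{a+1})$ well-spaced pieces across which $g$ does not increase and whose final values are non-increasing.
If $\mu$ equals $\mu(I)$ on all of them, then they are the required windows.
Otherwise we continue with a piece on which $\mu$ is larger. This can happen at most $k$ times.
\end{proof}

\section{Tubes}

Let $H$ be an induced subgraph of $G$. For $v\in V(H)$, let $\delta(v)$ be the number of neighbors of $v$ outside $H$, and let $T=\{v:\delta(v)>0\}$.
Consider separations $(A_i,B_i)_{i=0}^N$ of $H$ of order $p\le k$, with separators $S_i$, as produced by Lemma~\ref{lemma-windows}.
Each of the $p$ paths meets each $S_i$ exactly once.
By Ramsey's theorem, we can pass to a subsequence so that each path meets the separators either all in the same vertex or all in different vertices.
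Let $Z$ be the set of the vertices of the first kind, and call the paths of the second kind \emph{lanes}.
We identify each $S_i\setminus Z$ with the set of lanes.

For $i<j$, the \emph{segment} $H_{ij}$ is $H[B_i\cap A_j]-Z$.
A \emph{routing} is a system of $p-|Z|$ disjoint paths in $H_{ij}$ from $S_i\setminus Z$ to $S_j\setminus Z$.
We name its paths by their first vertices, and so a routing defines a permutation of the lanes.
A path of a routing \emph{sees} its own vertices and those of the adjacent components of the rest of $H_{ij}$.
The \emph{type} of $H_{ij}$ consists of:
\begin{itemize}
\item the set $\Pi$ of the permutations defined by its routings;
\item the graph $\Gamma$ on the lanes in which $c$ is adjacent to $c'$ if, in some routing, the path $c$ sees a neighbor of the path $c'$;
\item for each lane $c$, the set $Z_c$ of the vertices $z\in Z$ such that, in some routing, the path $c$ sees a neighbor of $z$; and
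\item the set $\Lambda$ of the lanes that see a vertex of $T$ in some routing.
\end{itemize}
Using Ramsey's theorem again, we can assume that all segments have the same type. We call the result a \emph{tube} of length $N$.
We always take $N$ to be large compared with $t$, $k$, and $\ell$.
Concatenating routings shows that $\Pi$ is a group, and that its elements are automorphisms of $\Gamma$ preserving $\Lambda$.

Let $Q$ be a component of $\Gamma$. Its \emph{region} $R$ is the component of $H_{0N}$ containing the lanes of $Q$.
The vertices of $R$ in $S_0$ and $S_N$ are its left and right \emph{ends}, and the other vertices form its \emph{interior}.
For $I\subseteq Q$, let $Z(I)=\bigcup_{c\in I}Z_c$.
We discard the first $t+2$ separations of the tube, so that every non-empty subset of the interior has at least $t+1$ neighbors in $G$.

Let $Q\square P_n$ be the Cartesian product of $Q$ with an $n$-vertex path. Its copies of $Q$ are its \emph{layers}.

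\begin{observation}\label{obs-product}
If $N$ is large compared with $n$ and $k$, then $R$ contains a model of $Q\square P_n$ in which each branch set of each lane $c$ is adjacent to all vertices of $Z_c$,
and the first and the last layer contain the left and the right ends, respectively.
\end{observation}
\begin{proof}
For each layer, reserve one segment for every edge of $Q$ and one for every pair $(c,z)$ with $z\in Z_c$.
Use a routing of this segment that provides the required connection, and follow it by a routing with the inverse permutation.
Add the connecting path to one of the branch sets, and cut the lanes between consecutive layers.
\end{proof}

We say that $Q$ is \emph{closed} if $\Lambda\cap Q=\emptyset$, and in this case we let $Q^+=Q$.
Otherwise, let $Q^+$ be obtained from $Q$ by adding a path $o_1\ldots o_{t+1}$ and joining $o_1$ to all lanes of $\Lambda\cap Q$.
We then say that $Q$ is \emph{framed} if $G-Z$ contains a model of $Q^+\square P_n$ with the adjacencies to $Z$ as in Observation~\ref{obs-product},
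where $n$ is large enough, in terms of $t$ and $k$, for the arguments of the next section.

The next lemma closes the lanes into a ring. A related step appears for $t=7$ in~\cite{erginsoy}.

\begin{lemma}\label{lemma-ring}
Let $Q$ be closed or framed, let $S\subseteq Q\cup\{o_1\}$ be a connected set in $Q^+$, and let $Z'\subseteq Z(Q)$.
If $0\le m\le\min(|S|,\,t+1-|S|-|Z'|)$, then $G$ has a minor consisting of a long product $S\square P_n$,
the vertices of $Z'$ with their adjacencies to all layers, and $m$ disjoint \emph{return edges} from the last layer to the first one.
\end{lemma}
\begin{proof}
Suppose first that $Q$ is closed. There are at least $t+1-|Q|-|Z(Q)|$ disjoint paths from the left ends to the right ends avoiding $Z(Q)$ and the interior of $R$.
Otherwise, a smaller set meeting all such paths, together with $Z(Q)$ and the $|Q|$ vertices of a middle separator, would be a cut of size at most $t$ in $G$.

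Take the product $Q\square P_{n+2m}$, these paths, and $Z(Q)\setminus Z'$, and reserve the $n$ middle layers of $S$.
We need $m$ disjoint paths between the first and the last reserved layer that avoid the other reserved vertices.
Consider a set $X$ of fewer than $m$ vertices. It misses a whole lane of $S$, and a whole layer of $Q$ on each side of the reserved part.
These two layers are joined by
$$|Q\setminus S|+|Z(Q)\setminus Z'|+\max(0,\,t+1-|Q|-|Z(Q)|)\ge m$$
internally disjoint paths: the lanes outside $S$, the paths through $Z(Q)\setminus Z'$, and the paths found above, extended along their lanes.
Hence $X$ is not a separator, and Menger's theorem applies.
If $Q$ is framed, then $m\le t$, and we argue in the same way using only the lanes $o_2,\ldots,o_{t+1}$.
\end{proof}

\section{Tokens}

In this section and the next one, $|\Lambda\cap Q|\le1$, and $c_0$ denotes the lane in $\Lambda\cap Q$, if there is one.
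A \emph{cell} is a block of $Q$ containing a triangle, or an edge of $Q$ in no such block.
If $c_0$ exists, then the edge $c_0o_1$ is one more cell. We identify cells with their vertex sets.
Two cells share at most one lane, and a lane outside a cell has at most one neighbor in it.
If $I\subseteq Q$ is a single lane or a cell with two lanes, let $d(I)$ be the number of vertices outside $I$ that belong to cells meeting $I$. Thus
$$d(c)=\sum_{D\ni c}(|D|-1),\qquad d(\{c,c'\})=d(c)+d(c')-2,$$
where the sum is over the cells containing $c$.

We describe models in $S\square P_n$ by moving labelled tokens on distinct lanes of $S$, one move per layer.
A token can be created on an empty lane, removed, slid along an edge to an empty lane, or \emph{replaced} by a new token on the same lane.
Each token traces a connected set. Two tokens \emph{meet} if one replaces the other or if they ever occupy adjacent lanes; their sets are then adjacent.
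A token \emph{meets} $z\in Z$ if it visits a lane $c$ with $z\in Z_c$.
An auxiliary token that meets $z$ and $z'$ can be added to the branch set of $z$, making it adjacent to $z'$.
Finally, a token at the end of a return edge in the last layer forms one branch set with the token at its other end.

\begin{lemma}\label{lemma-game}
Let $Q$ be closed or framed.
\begin{itemize}
\item[(i)] If $D$ is a cell containing a triangle, then $2|D|+|Z(D)|\le t$.
\item[(ii)] If $I\subseteq Q$ is a lane or a cell with two lanes and $d(I)\ge1$, then $2d(I)+|Z(I)|\le t-1$.
\item[(iii)] If $I$ is a lane or an edge of $Q$, then $|Z(I)|\le t-3$. If moreover $Q^+\ne I$, then $|Z(I)|\le t-4$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that (i) or (ii) fails.
In the first case, let $S=D$, $d=|D|-1$, and $s=\min(t,2d+1)$.
In the second case, let $S$ be the union of the cells meeting $I$, $d=d(I)$, and $s=\min(t,2d)$.
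Choose a set $Z'$ of $t-s$ vertices in $Z(D)$ or $Z(I)$, respectively.
Sliding on $S$ has two properties:
\begin{itemize}
\item if there are at most $d$ tokens, then any two of them can be made to meet, and each can be made to meet all of $Z'$;
\item if there are at most $d-1$ tokens, then they can be moved to any prescribed placement.
\end{itemize}
In case (i), this is Theorem~\ref{thm-wilson}.
In case (ii), first move all tokens off $I$. By Theorem~\ref{thm-wilson}, the tokens inside a cell can be rearranged freely, and any one token can be brought to $I$ and back.
From $I$, it can meet any other token and all of $Z'$, or move to an empty lane outside $I$. Both properties follow.

Let $m=\max(0,s-d-2)$ in case (i) and $m=\max(0,s-d-1)$ in case (ii).
Then $m\le d-1$, and Lemma~\ref{lemma-ring} provides $m$ return edges.
Start with tokens $a_1,\ldots,a_m$ on their ends, and use auxiliary tokens, one at a time, to make $Z'$ a clique.
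Then perform the following steps. Before and after each replacement or exchange, let all tokens present meet each other and $Z'$.
\begin{enumerate}
\item Create tokens $f_1,\ldots,f_{d-m}$.
\item For $i=1,\ldots,m$, replace $a_i$ by $b_i$.
\item In case (ii), replace $f_1$ by $y$. In case (i), let $x=b_1$ if $m\ge1$ and $x=f_2$ otherwise, and \emph{exchange} $f_1$ and $x$ for two new tokens as follows.
Move $f_1$ and $x$ to two lanes of a triangle whose third lane is empty, create $y$ on the third lane, replace $f_1$ by $y'$, and remove $x$.
Both $y$ and $y'$ meet both $f_1$ and $x$.
\item For $i=1,\ldots,m-1$, replace $b_{i+1}$ by a new copy of $a_i$. If $m\ge1$, replace $y$ by a new copy of $a_m$.
\item Remove all tokens except the copies, and move the copy of each $a_i$ to the return edge of $a_i$.
\end{enumerate}
The token $b_j$ meets $a_j,\ldots,a_m$ in step 2, and $a_1,\ldots,a_{j-1}$ in step 4. The tokens created in step 3 meet all $a_i$ in step 4.
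All other pairs meet in step 3 or are present at the same time.
We obtain $m+d+2\ge s$ branch sets in case (i) and $m+d+1\ge s$ in case (ii). With $Z'$, they give a $K_t$ minor, which is a contradiction.

For (iii), if $|Z(I)|\ge t-2$, then run the auxiliary tokens on $I$ one at a time, followed by two tokens, the second replacing the first. This gives $K_t$.
Suppose that $|Z(I)|=t-3$, and let $S$ consist of $I$ and one adjacent vertex of $Q^+$.
Lemma~\ref{lemma-ring} provides one return edge. Its token $a$ waits outside $I$ while the auxiliary tokens make $Z(I)$ a clique.
Then replace $a$ by $b$, $b$ by $b'$, and $b'$ by a copy of $a$, letting each of them visit all of $I$. This again gives $K_t$.
\end{proof}

\section{Counting degrees}

Let $e(Y)$ denote the number of edges of $R$ with at least one end in $Y$.

\begin{lemma}\label{lemma-count}
Let $|Q|\ge2$ and $|\Lambda\cap Q|\le1$. Suppose that
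\begin{itemize}
\item[(C1)] $2|D|+|Z(D)|\le t$ for every cell $D\subseteq Q$;
\item[(C2)] $2d(c)+|Z_c|\le t-1$ for every $c\in Q$;
\item[(C3)] every connected subset $Y$ of the interior that meets $T$ and has at most two neighbors in $R$ has exactly two, and satisfies $e(Y)+|Y\cap T|\le3|Y|$; and
\item[(C4)] $\sum_{v\in T\cap V(R)}(\min(\delta(v),t+1)-2)\le K$.
\end{itemize}
If $N$ is large compared with $k$ and $K$, then every lane of $Q$ lies in at least two cells, and equality holds in (C2) for every lane.
\end{lemma}
\begin{proof}
Call a lane \emph{shared} if it lies in at least two cells.
Every cell contains a shared lane, since otherwise $Q$ is closed and is a single cell, and by (C1) the interior of $R$ has at most $t$ neighbors.

A \emph{division} is a partition of $V(R)$ into connected \emph{parts} $J_c$ for $c\in Q$, such that $J_c$ contains the left end of $c$ and exactly one right end.
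We obtain one by extending the lanes.
Choosing a path between the two ends in each part gives a routing.
Hence adjacent parts correspond to adjacent lanes, the neighbors of $J_c$ in $Z$ belong to $Z_c$, and $T\cap V(R)\subseteq J_{c_0}$.

Consider a cell $D\subseteq Q$, and let $U=\bigcup_{c\in D}J_c$.
A \emph{linkage} is a system of $|D|$ disjoint paths in $U$ from the left ends to the right ends.
A vertex of $U$ is \emph{exposed} if it belongs to $T$ or has a neighbor in a part $J_{c'}$ with $c'\notin D$.

\begin{claim}\label{cl-thin}
We can redistribute $U$ among the parts $J_c$, $c\in D$, so that every exposed vertex stays in its part and there is a linkage $(P_c)_{c\in D}$ with $P_c\subseteq J_c$ and with vertex set $W$ such that
\begin{itemize}
\item every linkage contained in $W$ uses all vertices of $W$; and
\item each component of $R[U\setminus W]$ contains an exposed vertex and has neighbors on exactly one path $P_c$, where $c$ is shared.
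\end{itemize}
\end{claim}
\begin{subproof}
Choose a maximal set $X\subseteq U$ such that $W=U\setminus X$ contains a linkage $(P_c)$ and each component of $R[X]$ contains an exposed vertex.
Call a vertex of $W$ \emph{tight} if every linkage in $W$ uses it.
By maximality, the vertices of $W$ that are exposed or adjacent to $X$ are tight. So are the ends.

Suppose that $F$ is a component of the subgraph induced by the non-tight vertices of $W$.
Every tight vertex lies in a set of $|D|$ vertices separating the left ends from the right ends in $W$, and this set avoids $F$.
Therefore $F$ has at most two neighbors on each path $P_c$, since the middle one of three could be bypassed through $F$.
Thus $|N_G(F)|\le2|D|+|Z(D)|\le t$, a contradiction. Hence all vertices of $W$ are tight.

Let $v$ be an exposed vertex, originally in $J_c$.
Either $v$ has a neighbor in a part $J_{c'}$ with $c'\notin D$, and $c$ is the only neighbor of $c'$ in $D$; or $v\in T$, and $c=c_0$.
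In both cases $c$ is shared, and $P_c$ is the only path of the linkage that can see $v$.
Adding each component of $R[X]$ to the path adjacent to it gives the required division.
\end{subproof}

Apply Claim~\ref{cl-thin} to all cells $D\subseteq Q$, one after another.
The \emph{cross edges} of $D$ are the edges between distinct parts $J_c$, $J_{c'}$ with $c,c'\in D$.
Just after $D$ is processed, each of them joins two of the paths $P_c$.
Since exposed vertices stay in their parts, processing another cell changes neither the cross edges of $D$ nor the parts containing their ends.
Let $T_{c,D}$ be the set of the ends of these edges in $J_c$. For the cell $D=\{c_0,o_1\}$, let $T_{c_0,D}=T\cap V(R)$.
We call the sets $T_{c,D}$ the \emph{classes} of $J_c$.

\begin{claim}\label{cl-cross}
Let $D\subseteq Q$ be a cell, let $E$ be the set of its shared lanes, and let $\tau=\sum_{c\in E}|T_{c,D}|$.
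The number of ends of cross edges of $D$ in $\bigcup_{c\in E}J_c$, counted with multiplicity, is at most $2(|D|-1)\tau$.
If $E\ne D$, then it is at most $2(|D|-1)\tau-N+O_k(1)$.
\end{claim}
\begin{subproof}
Consider the paths $P_c$ and the set $W$ just after $D$ was processed.
Two linkages in $W$ differ by a permutation of $D$, which belongs to $\Pi$.
This permutation fixes each $c\in E$, since $c$ is either $c_0$ or the only neighbor in $D$ of some lane outside $D$.
In particular, for $c\in E$ and $c'\in D\setminus\{c\}$, no two edges between $P_c$ and $P_{c'}$ have their ends in opposite orders on the two paths.
Hence there are at most $|T_{c,D}|+|T_{c',D}|$ such edges. This settles the case $E=D$.

Now let $u\in D\setminus E$, and let $P_u=x_0\ldots x_l$. We claim that
\begin{equation}\label{eq-slow}
l-1\le\tau/(|E|+1).
\end{equation}
A \emph{cut} is a set of $|D|$ vertices separating the left ends from the right ends in $W$.
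Cuts are closed under taking the earlier or the later vertex on each path, and every vertex of $W$ lies in a cut.
Thus in a maximal chain of cuts, consecutive cuts $L$ and $L'$ differ by one step on each path of some set $I\subseteq D$.
Draw an arc $c\to c'$ between distinct lanes of $I$ if the vertex of $L$ on $P_c$ is adjacent to the vertex of $L'$ on $P_{c'}$.
The resulting digraph is strongly connected, as otherwise advancing only on a proper subset with no outgoing arc would give a cut between $L$ and $L'$.
If $|I|\ge2$, then each lane of $I$ lies on a directed cycle, and so is moved by some linkage. Therefore $|I|\ge2$ implies $I\cap E=\emptyset$.

Let $L_i\ni x_i$ and $L'_i\ni x_{i+1}$ be consecutive cuts of the chain. They agree on the shared lanes.
For $1\le i\le l-1$, let $F_i$ be the set of the vertices of the non-shared paths strictly between $L_{i-1}$ and $L'_i$; note that $x_i\in F_i$.
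No vertex of $F_i$ is exposed or has a neighbor in $U\setminus W$, and $F_i$ has at most $2|D\setminus E|$ neighbors on the non-shared paths.
By (C1), it has at least $2|E|+1$ neighbors on the shared paths.
They belong to the sets $T_{c,D}$ and lie between $L_{i-1}$ and $L_i$, inclusive.
Summing over $i$ gives $(l-1)(2|E|+1)\le\tau+(l-1)|E|$, which is (\ref{eq-slow}).

Let $b=|D\setminus E|$. The number we want to bound is at most
$$2(|E|-1)\tau+b\tau+b|E|\Bigl(\frac{\tau}{|E|+1}+2\Bigr)=2(|D|-1)\tau-\frac{b\tau}{|E|+1}+2b|E|.$$
Since $l\ge N$, the claim follows from (\ref{eq-slow}).
\end{subproof}

From now on we work in the final division. Fix a shared lane $c$, and let $a$ and $b$ be the ends in $J_c$.
For $Y\subseteq J_c$, let $e'(Y)$ be the number of edges of $R[J_c]$ with an end in $Y$, and let $\kappa(Y)$ be the number of vertices of $Y$ that lie in some class.
We have:
\begin{itemize}
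\item[$(*)$] A connected subset of $J_c$ meeting two classes meets every $a$--$b$ path in $J_c$.
\end{itemize}
Indeed, otherwise two neighbors of $c$ from different cells would be adjacent in $\Gamma$, or a lane other than $c_0$ would see $T$.

\begin{claim}\label{cl-piece}
Let $Y\subseteq J_c\setminus\{a,b\}$ be connected.
If $Y$ meets no class, then it has at least four neighbors in $J_c$.
If $Y$ meets exactly one class and has at most two neighbors in $J_c$, then it has exactly two and $e'(Y)+\kappa(Y)\le3|Y|$.
\end{claim}
\begin{subproof}
The first statement holds since $d(c)\ge2$, and thus $|Z_c|\le t-5$ by (C2).
For the class $T\cap V(R)$, the second statement is (C3).
Suppose that the class is $T_{c,D}$ for a cell $D\subseteq Q$, and consider the division and the path $P_c$ just after $D$ was processed.
The path $P_c$ meets $Y$, and it uses no cross edge of $D$. Hence $Y$ has two neighbors in $J_c$, and both lie on $P_c$.

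Suppose that $Y'$ is a component of $R[Y]-V(P_c)$. The cross edges of $D$ incident with $Y$ have their ends in $Y$ on $P_c$, and so all neighbors of $Y'$ in $R$ lie on $P_c$.
Each of the other paths and each part outside $D$ is connected, avoids $P_c$, and contains an end; so it avoids $Y'$.
Thus $Y'$ is a component of $R[U\setminus W]$ without an exposed vertex, contrary to Claim~\ref{cl-thin}.
Therefore $Y$ is a subpath of $P_c$, which is an induced path, and $e'(Y)+\kappa(Y)\le2|Y|+1\le3|Y|$.
\end{subproof}

\begin{claim}\label{cl-part}
$|E(R[J_c])|+\sum_{D\ni c}(|D|-1)|T_{c,D}|\le(1+d(c))|J_c|$.
\end{claim}
\begin{subproof}
Let $a=v_0,\ldots,v_r=b$ be the vertices lying on all $a$--$b$ paths in $J_c$, in order.
By $(*)$, every other vertex lies in at most one class.
Let $Y$ be a component of $R[J_c]-\{v_0,\ldots,v_r\}$. Its neighbors in $J_c$ are among $v_{i-1}$ and $v_i$ for some $i$.
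If $Y$ meets at most one class, then $e'(Y)+\kappa(Y)\le3|Y|$ by Claim~\ref{cl-piece}.

Suppose that $Y$ meets at least two classes. By $(*)$, all $v_{i-1}$--$v_i$ paths in $J_c$ pass through $Y$. Two of them are internally disjoint.
Add to $R[Y\cup\{v_{i-1},v_i\}]$ a vertex $x$ adjacent to the vertices of $Y$ in one of the classes it meets, and a vertex $x'$ adjacent to those in the other classes.
By $(*)$, there is no cross on $(v_{i-1},x,v_i,x')$. Let $Y'$ be one of the sets given by Theorem~\ref{thm-two}(a).
By Claim~\ref{cl-piece}, it meets a class, and so it has at most two neighbors in $J_c$.
Also $Y'\ne Y$, as $Y$ has four neighbors in the new graph.
Hence one of the two internally disjoint paths avoids $Y'$, and by $(*)$ the set $Y'$ meets only one class.
By Claim~\ref{cl-piece}, at most $3|Y'|$ edges of the new graph are incident with $Y'$.
In a graph drawn in a disc with four boundary vertices and $j$ other vertices, at most $3j+1$ edges are incident with the latter.
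Consequently $e'(Y)+\kappa(Y)\le3|Y|+1$.

For each $i$, the extra $1$ occurs at most once, and only if $v_{i-1}v_i$ is not an edge. Therefore
$$|E(R[J_c])|\le r+\sum_Y(3|Y|-\kappa(Y)).$$
Thus the left-hand side of the claim is bounded by charging $1+d(c)$ to each $v_i$, charging $2+(|D|-1)$ to any other vertex in a class $T_{c,D}$, and charging $3$ to each remaining vertex.
Since $c$ lies in at least two cells, all these charges are at most $1+d(c)$.
\end{subproof}

Every interior vertex $v\in J_c$ satisfies $t+1\le\deg_R v+|Z_c|+\min(\delta(v),t+1)$.
Sum this over the parts of the shared lanes, and use Claim~\ref{cl-cross}, (C4), and Claim~\ref{cl-part}. We get
$$0\le\sum_{c\text{ shared}}\bigl(2d(c)+|Z_c|+1-t\bigr)|J_c|-\eta N+O_{k,K}(1),$$
where $\eta=1$ if some lane is not shared and $\eta=0$ otherwise.
All coefficients in the sum are non-positive by (C2), and $|J_c|\ge N$. Hence they are all zero, and $\eta=0$.
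\end{proof}

\begin{corollary}\label{cor-cycle}
Let $Q$ be closed or framed, with $|Q|\ge2$ and $|\Lambda\cap Q|\le1$, and suppose that (C3) and (C4) hold.
Then $Q$ is closed, and either $|Q|=2$, or $Q$ is a cycle of length at least four and the sets $Z_c$ for $c\in Q$ are equal and have size $t-5$.
\end{corollary}
\begin{proof}
We can assume that $Q^+$ has at least three vertices. Then Lemma~\ref{lemma-game} gives (C1) and (C2), and Lemma~\ref{lemma-count} applies.
Some lane of $Q$ is not a cutvertex of $Q^+$. It lies in two cells, and so its block $B\subseteq Q$ is $2$-connected and triangle-free.
For each edge $cc'$ of $B$, Lemma~\ref{lemma-game}(ii) gives
$$2(d(c)+d(c')-2)+|Z_c\cup Z_{c'}|\le t-1=2d(c)+|Z_c|.$$
Hence $d(c')=2$ and $Z_{c'}\subseteq Z_c$. By symmetry, all lanes of $B$ have degree two in $Q^+$ and the same set $Z_c$, of size $t-5$.
Thus $B=Q^+$ is a cycle.
\end{proof}

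\section{Small separations}

\begin{lemma}\label{lemma-nochain}
For every $k$, the length of a strict $k$-chain in $G$ is bounded by a function of $k$ and $t$.
\end{lemma}
\begin{proof}
Otherwise, Lemma~\ref{lemma-windows} with $g=0$ gives a long tube in $H=G$.
As the windows are at distance more than $k$, each segment has a vertex outside the separators.
By Observation~\ref{obs-comp}, there is at least one lane. Let $Q$ be a component of $\Gamma$. It is closed, and (C3) and (C4) are vacuous.
The interior of its region has at least $t+1$ neighbors, so $2|Q|+|Z(Q)|\ge t+1$.
By Lemma~\ref{lemma-game}(iii), $|Q|\ge2$.

Suppose that $Q=\{c,c'\}$. Then Lemma~\ref{lemma-game}(iii) gives $|Z(Q)|=t-3$ and $|Z_c|,|Z_{c'}|\le t-4$. Choose $z\in Z_c\setminus Z_{c'}$.
The same separations form a tube in $H=G-z$, with $T=N(z)$ and $c_0=c$.
In this tube $d(c)=2$ and $d(c')=1$, and since $z$ is no longer counted, (C1) and (C2) hold.
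Condition (C3) is vacuous by the connectivity of $G$, and (C4) holds since $\delta\le1$.
But $c'$ lies in only one cell, contradicting Lemma~\ref{lemma-count}.

By Corollary~\ref{cor-cycle}, $Q$ is a cycle whose lanes all have the same set $Z_c=Z'$, of size $t-5$.
The graph $G-Z'$ is $6$-connected. It suffices to find a $K_5$ model in $G-Z'$ such that each branch set contains a vertex of a product given by Observation~\ref{obs-product},
and $t$ vertices of the product are unused. Indeed, we can contract the unused vertices into $Z'$ to make it a clique.

Suppose first that $G-Z'$ has a path from the left ends to the right ends avoiding the interior of $R$.
In $Q\square P_n$, take the following five branch sets: the layers $1$ and $n-2$, joined along one lane; three arcs partitioning the layer $n-1$; and the layer $n$ with the interior of the path.
They form the required model.

If there is no such path, then a middle separator $\Omega$ of $R$ splits $G-Z'$ into two sides, each containing one half of $R$.
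Order $\Omega$ according to the cycle $Q$.
If one side has a cross on $\Omega$, then take a product in the half of $R$ on the other side.
Split its layer containing $\Omega$ into four arcs, each containing one end of the cross. With the cross, these arcs give $K_4$, and the next layer is the fifth branch set.
If neither side has a cross, then $G-Z'$ is planar by Theorem~\ref{thm-two}(b). This is impossible, as its minimum degree is at least six.
\end{proof}

The second part of the next corollary follows the idea of recursive understanding from parameterized algorithms, see~\cite{chitnis}.

\begin{corollary}\label{cor-unbreak}
\begin{itemize}
\item[(a)] If $|N(Y)|\le k$ and $G[Y]$ has tree-width at most $w$, then $|Y|$ is bounded by a function of $k$, $w$, and $t$.
\item[(b)] Let $k_0$ be an integer and $f$ a function. If $G$ is sufficiently large, then there are $M\ge k_0$ and a set $Y$ with $|N(Y)|\le2k_0$ and $|Y|\ge f(M)$,
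such that every separation of $G[N[Y]]$ of order at most $k_0$ has a side with at most $M$ vertices.
\end{itemize}
\end{corollary}
\begin{proof}
Strictly decreasing sets $Y_0\supsetneq Y_1\supsetneq\cdots$ with boundedly many neighbors give a strict chain $(V(G)\setminus Y_i,N[Y_i])$.

For (a), root a tree-decomposition of $G[Y]$, and let $Y_0$ be a largest component of $G[Y]$.
Let $Y_{i+1}$ be a largest component obtained from $Y_i$ by deleting the highest bag that meets it.
Then $|N(Y_i)|\le k+w+1$. By Observation~\ref{obs-comp}, each step decreases the size by at most a bounded factor, as long as the set is large. Now apply Lemma~\ref{lemma-nochain}.

For (b), choose $M_0\gg M_1\gg\dots\gg k_0$, with more terms than the length of any strict $2k_0$-chain, and start with $Y_0=V(G)$.
Suppose that $|N(Y_i)|\le2k_0$ and $|Y_i|\ge M_i-2k_0\ge f(M_{i+1})$.
If $Y_i$ and $M_{i+1}$ are not as required, then $G[N[Y_i]]$ has a separation $(A,B)$ of order at most $k_0$ with $|A|,|B|>M_{i+1}$.
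By symmetry, $A\setminus B$ contains at most $k_0$ vertices of $N(Y_i)$, and we continue with $Y_{i+1}=Y_i\cap(A\setminus B)$.
The process stops by Lemma~\ref{lemma-nochain}.
\end{proof}

\section{Large tree-width}\label{sec-large}

We use the following part of the structure theorem of Diestel, Kawarabayashi, Müller, and Wollan~\cite[Theorem 2]{dkmw}.

\begin{theorem}\label{thm-structure}
For all $t\ge5$ and $\beta\ge3$ there exists $\alpha$, and for every $r\ge\beta$ there exists $w$, such that the following holds.
If $G'$ has no $K_t$ minor and has tree-width at least $w$, then there is a set $Z_0$ of at most $\alpha$ vertices such that $G'-Z_0$ is the edge-disjoint union of
a graph $G_0$ drawn in a surface of Euler genus at most $\alpha$ and of \emph{vortices}, with the following properties.
\begin{itemize}
\item Each vortex $V$ meets the rest of $G'-Z_0$ in a set $\Omega(V)\subseteq V(G_0)$, which is the intersection of $G_0$ with a closed disc and lies on its boundary. The discs have disjoint interiors.
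\item At most $\alpha$ vortices are \emph{large}. Each of them has a path-decomposition of adhesion at most $\alpha$ whose $i$-th bag contains the $i$-th vertex of $\Omega(V)$ along the boundary of the disc.
\item The other vortices are \emph{small}: $|\Omega(V)|\le3$, and any two vertices of $\Omega(V)$ are joined by a path in $V$ with no inner vertex in $\Omega(V)$.
Let $G'_0$ be obtained from $G_0$ by drawing \emph{virtual} edges that make these sets cliques.
\item $G'_0$ contains an $r$-wall drawn in a closed disc. Each large vortex $V$ is enclosed by $\beta$ disjoint concentric cycles of $G'_0$, and $\Omega(V)$ is joined to the wall by $\beta$ disjoint paths.
The closed discs bounded by the outermost cycles are disjoint from each other and from the disc of the wall.
\end{itemize}
\end{theorem}

Suppose for a contradiction that $G$ is very large. Let $\beta=5t+2$, take $\alpha$ from Theorem~\ref{thm-structure}, and let $k_0=2\beta+3\alpha+2$.
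Below, we choose $r$ in terms of $M$ and $t$. Apply Corollary~\ref{cor-unbreak}(b) with $f$ growing so fast that, by part (a), the graph $G'=G[N[Y]]$
has tree-width large enough for Theorem~\ref{thm-structure} with this $r$.
From now on, $O(1)$ stands for quantities bounded in terms of $t$ and $M$, and in particular independent of $r$.

\begin{lemma}\label{lemma-common}
For every $\Delta_0$, any $t-4$ vertices have only $O_{\Delta_0}(1)$ common neighbors in $Y$ of degree at most $\Delta_0$.
\end{lemma}
\begin{proof}
Let $Z'$ be the set of these $t-4$ vertices and $S$ the set of all their common neighbors, and suppose that the conclusion is false.
Call a path of $G'$ \emph{thin} if it has at most $M$ vertices, each of degree at most $M$ in $G'$.
Each vertex lies on $O(1)$ thin paths. So we can choose a set $W\subseteq S\cap Y$ of $t-5$ vertices of degree at most $\Delta_0$,
such that no thin path joins a vertex of $W$ to another one or to $N(Y)$.

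We claim that $G''=G-Z'-W$ is $4$-connected. Otherwise, take a proper separation of $G''$ of order at most three, add $Z'\cup W$ to both sides, and restrict it to $G'$.
Its order is at most $k_0$, and so one side has at most $M$ vertices.
Let $F$ be a component of $G''$ minus the separator on that side. Since $G-Z'$ is $5$-connected, $F$ has two neighbors $w,w'\in W$.
A path from $w$ to $w'$ through $F$, stopped at its first vertex in $N(Y)$ if there is one, lies in the small side. All its vertices in $F$ have degree at most $M$ in $G'$.
This contradicts the choice of $W$, provided that we allow the ends of thin paths to have degree up to $\max(M,\Delta_0)$, as we may.

If $G''$ has a $K_4$ minor rooted in $S\setminus W$, then contracting $W$ into $Z'$ gives $K_t$.
Hence by Theorem~\ref{thm-k4}, $G''$ is planar and any four vertices of $S\setminus W$ lie on a common face.
Two faces share at most two vertices, so the whole set $S\setminus W$ lies on one face.
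By Euler's formula, $\sum_{v\in V(G'')}(\deg_{G''}v-6)\le-2|S\setminus W|$.
On the other hand, in $G-Z'$ the vertices of $S$ have degree at least five and all other vertices have degree at least six.
So the sum is at least $-|S|-t\Delta_0$. Thus $|S|\le t(\Delta_0+2)$, a contradiction.
\end{proof}

In a small vortex $V$, each component of $V-\Omega(V)$ that avoids $N(Y)$ has at least $t-2$ neighbors in $Z_0$.
By Observation~\ref{obs-comp}, only $O(1)$ small vortices have a vertex outside $\Omega(V)$.
Let $X$ consist of $Z_0$, $N(Y)$, and the sets $\Omega(V)$ of these small vortices, so that $|X|=O(1)$.
Every virtual edge that is not an edge of $G$ has both ends in $X$.

Consider a large vortex, and number its cycles $C_1,\ldots,C_\beta$ from the inside.
Choose them again one by one from the inside, so that they bound minimal discs; we allow $C_1$ to meet $\Omega(V)$.
Then every vertex of $C_{i+1}$ shares a face with a vertex of $C_i$, and every vertex of $C_1$ is incident with the face containing the vortex.
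Consequently, we can draw a \emph{radial curve} from each vertex of $C_\beta$ to $\Omega(V)$ that meets $G'_0$ only in one vertex of each cycle and in its last point.
We draw them so that two curves reaching the same vertex or face coincide from there on.

A \emph{sector} is the part of $G'$ between the curves starting at two consecutive vertices of $C_\beta$, including the corresponding part of the vortex.
Each small vortex goes with its virtual edges, which we may duplicate for this purpose.
A sector is cut off by the two curves, two adhesion sets, and $Z_0$, that is, by at most $k_0$ vertices.
We take $r>M$, and since the wall is on the other side, \emph{each sector has at most $M$ vertices}.

Let $C=C_{4t+1}$ and $O_i=C_{4t+1+i}$ for $1\le i\le t+1$. We call $C_1,\ldots,C_{4t}$ the \emph{inner} cycles.
Let $\Delta\subseteq V(G'_0)$ consist of the vertices that lie in none of the open discs bounded by the cycles $O_1$ of the large vortices,
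and of the vertices joined to some $O_1$ by a path of $G'_0$ avoiding the corresponding $C$.
Let $T_0$ be the set of the neighbors of $\Delta$ in $G'_0$; they lie on the cycles $C$. For $v\in T_0$, let $\delta_0(v)$ be the number of its neighbors in $\Delta$.

A vertex of $\Delta\setminus X$ of degree at most five in $G'_0$ has at least $t-4$ neighbors in $Z_0$. By Lemma~\ref{lemma-common}, there are $O(1)$ such vertices.
Take the edges of $G'_0$ incident with $\Delta$, and for each large vortex add a cycle through the vertices of $T_0$ on $C$, bounding a face.
Euler's formula for this graph gives
\begin{equation}\label{eq-euler}
\sum_{v\in\Delta}(\deg_{G'_0}v-6)+\sum_{v\in T_0}(\delta_0(v)-2)+2\sum_\phi(|\phi|-3)\le O(1),
\end{equation}
where $\phi$ ranges over the faces other than those of the large vortices.

\begin{lemma}\label{lemma-short}
$|T_0|=O(1)$.
\end{lemma}
\begin{proof}
Suppose that $T_0$ is very large compared with $t$ and $M$. For $v\in T_0$, let $\omega(v)=\min(\delta_0(v),t+1)-2$. By (\ref{eq-euler}), the sum of these weights is at most $O(1)$.
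The radial curves meet the cycles $C$ in \emph{landing vertices}, which cut these cycles into arcs, each contained in a sector.
Hence there are many arcs, each of weight $O(1)$ in absolute value.
For each landing vertex, fix one radial curve through it. Outside the disc bounded by $C$, these curves share no vertex or face.

List the arcs of all large vortices in order. By Observation~\ref{obs-seq}, there are many long runs of consecutive arcs with non-positive total weight.
Choose a run that belongs to one vortex, does not pass the start of its path-decomposition, and has no vertex of $X$ between its first and last curves on or outside $C$, up to $C_\beta$.
Let $\gamma_0,\ldots,\gamma_n$ be its curves. Let $H=G-\Delta$, and let $Y_i$ be the part of $H$ strictly between $\gamma_i$ and $\gamma_n$, without $X$ and the two adhesion sets of the vortex.
The separations $(V(H)\setminus Y_i,N_H[Y_i])$ form an $O(1)$-chain; we add $X\cap V(H)$ and the vertices of $\gamma_n$ in $H$ to all their separators.
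Apply Lemma~\ref{lemma-windows}, with $g_i$ the total weight of the first $i$ arcs, and pass to a tube.

The set $Z$ contains the vertices just added. Thus it meets every inner cycle, and it contains the ends of the edges of $G'_0$ in $H$ that are not edges of $G$.
It contains no vertex of $C$ between the first and the last window.
Each vertex of $Z$ on an inner cycle has two neighbors on that cycle. By shortening the tube, we can assume that these neighbors do not lie in its segments.
We also drop the first and the last separation.
Within the segments, $T$ coincides with $T_0$ and $\delta$ with $\delta_0$.
The cycle $C$ runs through all segments, and so these vertices of $T$ lie in the region $R$ of a single component $Q$.

Since $g$ is non-increasing on the windows, (C4) holds with $K$ bounded in terms of $t$, $M$, and $\ell$.
Between two fixed radial curves there is a path from $C$ to $O_1$, and from each $O_i$ to $O_{i+1}$, since the curves use distinct faces of each annulus.
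Moreover, each vertex of $T$ is joined to $O_1$ by a path through $\Delta$ that crosses no radial curve.
Using arcs of $O_1,\ldots,O_{t+1}$ as the lanes $o_1,\ldots,o_{t+1}$, the proof of Observation~\ref{obs-product} shows that $Q$ is framed.

\begin{claim}
Condition (C3) holds.
\end{claim}
\begin{subproof}
Let $F$ be a connected subset of the interior that meets $T$ and has at most two neighbors in $R$.
The cycle $C$ passes through $F$, so $F$ has exactly two neighbors $u$ and $v$ in $R$, both on $C$.
An inner cycle meeting $F$ would have to leave it through a third one. Hence $F$ lies in $G'_0$, between $C_{4t}$ and $O_1$.
In the plane graph drawn in the disc bounded by $O_1$, contract $\Delta$ to a vertex $x$, and contract the path $C-F$ to the edge $uv$ so that $uvx$ is a triangle.
Counting the edges on $F\cup\{u,v,x\}$ gives $e(F)+|F\cap T|\le3|F|$.
\end{subproof}

\begin{claim}
$|\Lambda|=1$.
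\end{claim}
\begin{subproof}
Suppose that $c,c'\in\Lambda$ are distinct. Concatenating routings gives two disjoint connected sets in $R$
that contain vertices $y_1,y_3\in T$ and $y_2,y_4\in T$, respectively, where $y_1,\ldots,y_4$ appear on $C$ in this order.
These four vertices lie on one face of $G'_0-\Delta$ inside the disc bounded by $O_1$, so the two sets cannot both stay outside $C_1$.
Hence $R$ meets all $4t$ inner cycles. Each of them must leave $R$ through an end, and thus $|Q|\ge2t$.

Split $Q$ into two connected sets containing $c$ and $c'$. By symmetry, the set $Q'$ containing $c$ has at least $t$ lanes.
Put $t$ tokens on $o_2,\ldots,o_{t+1}$. Move the first one to $c'$.
Move the others through $o_1$ into $Q'$, filling the lanes farthest from $c$ first; each of them meets the first token.
Remove the first token, move the others back, and repeat. This gives a $K_t$ minor, a contradiction.
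\end{subproof}

By Corollary~\ref{cor-cycle}, we have $|Q|=1$. Let $V_0$ be the set of the vertices on all paths between the two ends of $R$, so that $|V_0|\ge N$.
Each component of $R-V_0$ has at most two neighbors in $R$, and so it meets $T$ by Lemma~\ref{lemma-game}(iii) and the connectivity of $G$.
By (C3), we get $|E(R)|+|T\cap V(R)|\le3|V(R)|-N$. By (C4),
$$\sum_{v\in V(R)}\bigl(\deg_Rv+\min(\delta(v),t+1)\bigr)\le6|V(R)|-2N+K.$$
However, an interior vertex contributing at most five to this sum has bounded degree and at least $t-4$ neighbors in $Z$.
By Lemma~\ref{lemma-common}, there are $O(1)$ such vertices. This is a contradiction for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Lemma~\ref{lemma-short} and (\ref{eq-euler}), all but $O(1)$ vertices of $\Delta$ lie outside $X$, have degree six in $G'_0$, and are incident only with triangles.
Choose $r$ so large that the disc of some large subwall contains only such vertices.
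This disc contains a hexagonal ball of the triangular lattice, of radius as large as we need in terms of $t$.

Inside this ball, take $t$ much smaller balls, far from each other and from its boundary.
If one of them has fewer neighbors in $Z_0$ than the large ball, then repeat this inside it.
After at most $\alpha$ repetitions, we have a ball $P$ with well-separated balls $P_1,\ldots,P_t$ inside it, each adjacent to all of $Z'=N(P)\cap Z_0$.
If $|Z'|\ge t-4$, then take a $K_4$ model in $P$ whose branch sets contain $P_1,\ldots,P_4$ and avoid the other small balls.
Contracting those balls into vertices of $Z'$ gives $K_t$.

Hence $|Z'|\le t-5$. As $G$ has minimum degree at least $t+1$, we have $|Z'|=t-5$, and every vertex of $P$ is adjacent to all of $Z'$.
The graph $G-Z'$ is $6$-connected, and thus non-planar.
By Theorem~\ref{thm-two}(b), there is a cross on the boundary cycle of $P$ avoiding $Z'$ and the interior of $P$.
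Four arcs of this cycle with the cross, and the next cycle inside $P$, form a $K_5$ model.
Contracting the remaining vertices of $P$ into $Z'$ extends it to a $K_t$ model. This contradiction finishes the proof.
\end{proof}

\section{Rooted minors}

The following lemma is a standard variant of an argument of Robertson and Seymour~\cite{rs13}; we include the proof for completeness.

\begin{lemma}\label{lemma-root}
Let $X$ be a set of $t$ vertices of a graph $F$, and let $B_1,\ldots,B_{2t}$ be disjoint non-empty sets.
Suppose that each $B_i$ disjoint from $X$ is connected and adjacent to all the others, and that each component of every other $B_i$ meets $X$.
Suppose also that no separation $(A,A')$ of order less than $t$ has $X\subseteq A$ and $A\cap B_i=\emptyset$ for some $i$.
Then $F$ has a $K_t$ minor rooted at $X$.
\end{lemma}
\begin{proof}
We use induction on $|V(F)|$. If there is such a separation of order exactly $t$ with $A\ne X$,
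then link $X$ to $A\cap A'$ by Menger's theorem, and apply induction to $F[A']$ with the sets $B_j\cap A'$.
Otherwise, the hypotheses are preserved when we delete an isolated vertex outside $X\cup\bigcup B_i$,
or contract an edge not contained in $X$ that lies inside some $B_i$ or has an end outside $X\cup\bigcup B_i$.
So we can assume that $F-X$ is a clique formed by at least $t$ one-vertex sets $B_i$.
By König's theorem, there is a matching from $X$ into this clique that covers $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rooted}]
The first statement follows from Theorem~\ref{thm-main}, applied to $K_{2t}$, and Lemma~\ref{lemma-root}.

For the second one, we can assume that $\varepsilon<1$. Let $q=\lceil(2/3-\varepsilon/2)t\rceil$ and $\theta=\varepsilon/10$; we omit the rounding of $\theta t$.
With high probability, the random graph $F=G(4t,1/2)$ is $2q$-connected and has the following property:
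\begin{itemize}
\item[$(\dagger)$] among any $4\theta t$ disjoint non-empty sets, split into two families of size $2\theta t$, some two sets from different families are non-adjacent.
\end{itemize}
Indeed, each family contains $\theta t$ sets of size at most $4/\theta$. There are $e^{O(t\log t)}$ choices of these sets, and for each choice all required adjacencies are present with probability $e^{-\Omega(t^2)}$.

Let $P$ be the graph on $\{1,\ldots,n\}$ in which two numbers are adjacent if they differ by at most $q$.
Identify the set $L$ of its first $q$ vertices and the set $L'$ of its last $q$ vertices with distinct vertices of $F$, and let $X$ consist of $t$ other vertices of $F$.
The resulting graph is $2q$-connected, since separating a vertex of $P$ from $F$ requires $q$ consecutive vertices on each side of it.

Suppose that it has a $K_t$ minor rooted at $X$.
Let $\mathcal A$, $\mathcal B$, $\mathcal C$, and $\mathcal D$ be the families of the branch sets that meet only $L$, only $L'$, both, and neither, respectively.
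Then $|\mathcal A|+|\mathcal C|\le q$ and $|\mathcal B|+|\mathcal C|\le q$, and $|\mathcal D|<4\theta t$ by $(\dagger)$.

We claim that $|\mathcal A|+|\mathcal B|\le q+1+4\theta t$. We can assume that $|\mathcal A|\ge2\theta t$.
Order the sets of $\mathcal A$ by their largest vertices in $P$, and let $j$ be the largest vertex of the $(2\theta t)$-th one.
All but at most $2\theta t$ sets of $\mathcal A$ meet the interval $[j,j+q]$.
A set of $\mathcal B$ avoiding this interval has no vertex in $[1,j+q]$, and so no edge of $P$ joins it to any of the first $2\theta t$ sets of $\mathcal A$.
By $(\dagger)$, there are fewer than $2\theta t$ such sets. The claim follows.

Adding the inequalities gives $2t\le3q+1+12\theta t$, which is false for large $t$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bkmm} T. Böhme, K. Kawarabayashi, J. Maharry, and B. Mohar. Linear connectivity forces large complete bipartite minors. \emph{J. Combin. Theory Ser. B} 99, 2009.
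\bibitem{bmm} T. Böhme, J. Maharry, and B. Mohar. $K_{a,k}$ minors in graphs of bounded tree-width. \emph{J. Combin. Theory Ser. B} 86, 2002.
\bibitem{chitnis} R. Chitnis, M. Cygan, M. Hajiaghayi, Ma. Pilipczuk, and Mi. Pilipczuk. Designing FPT algorithms for cut problems using randomized contractions. \emph{SIAM J. Comput.} 45, 2016.
\bibitem{dkmw} R. Diestel, K. Kawarabayashi, T. Müller, and P. Wollan. On the excluded minor structure theorem for graphs of large tree-width. \emph{J. Combin. Theory Ser. B} 102, 2012. arXiv:0910.0946.
\bibitem{dvorak} Z. Dvořák. Extremal function for rooted $K_5$ minors. arXiv:2609.13818, 2026.
\bibitem{dnr} Z. Dvořák, S. Norin, and N. Rahman. Every graph with no $K_7^{=}$ minor is 6-colorable. arXiv:2609.17760, 2026.
\bibitem{erginsoy} C. Erginsoy. Large seven-connected graphs with no $K_7$ minor are two-apex. arXiv:2612.07532, 2026.
\bibitem{fw} R. Fabila-Monroy and D. R. Wood. Rooted $K_4$-minors. \emph{Electron. J. Combin.} 20(2), 2013.
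\bibitem{fkmpw} J.-O. Fröhlich, K. Kawarabayashi, T. Müller, J. Pott, and P. Wollan. Linkages in large graphs of bounded tree-width. arXiv:1402.5549, 2014.
\bibitem{fm} J.-O. Fröhlich and T. Müller. Linear connectivity forces large complete bipartite minors: An alternative approach. \emph{J. Combin. Theory Ser. B} 101, 2011.
\bibitem{hadwiger} H. Hadwiger. Über eine Klassifikation der Streckenkomplexe. \emph{Vierteljschr. Naturforsch. Ges. Zürich} 88, 1943.
\bibitem{kntw1} K. Kawarabayashi, S. Norine, R. Thomas, and P. Wollan. $K_6$ minors in 6-connected graphs of bounded tree-width. \emph{J. Combin. Theory Ser. B} 129, 2018.
\bibitem{kntw2} K. Kawarabayashi, S. Norine, R. Thomas, and P. Wollan. $K_6$ minors in large 6-connected graphs. \emph{J. Combin. Theory Ser. B} 129, 2018.
\bibitem{kostochka} A. V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica} 4, 1984.
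\bibitem{mader} W. Mader. Homomorphiesätze für Graphen. \emph{Math. Ann.} 178, 1968.
\bibitem{ns} S. Norin and R. Steiner. A proof of the linear Hadwiger conjecture. arXiv:2610.05291, 2026.
\bibitem{openai} OpenAI. A counterexample to Hadwiger's conjecture. Preprint, 2026.
\bibitem{rs9} N. Robertson and P. D. Seymour. Graph minors. IX. Disjoint crossed paths. \emph{J. Combin. Theory Ser. B} 49, 1990.
\bibitem{rs13} N. Robertson and P. D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63, 1995.
\bibitem{seymour} P. D. Seymour. Disjoint paths in graphs. \emph{Discrete Math.} 29, 1980.
\bibitem{thomas} R. Thomas. $K_t$ minors in large $t$-connected graphs. Lecture slides, 2009.
\bibitem{thomason} A. Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.} 95, 1984.
\bibitem{thomassen} C. Thomassen. 2-linked graphs. \emph{European J. Combin.} 1, 1980.
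\bibitem{wilson} R. M. Wilson. Graph puzzles, homotopy, and the alternating group. \emph{J. Combin. Theory Ser. B} 16, 1974.
\bibitem{wollan} P. Wollan. Extremal functions for rooted minors. \emph{J. Graph Theory} 58, 2008.
\bibitem{wood} D. R. Wood. Contractibility and the Hadwiger conjecture. \emph{European J. Combin.} 31, 2010.
\end{thebibliography}

\end{document}
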